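\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbI}{\mathbb I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\hI}{\widehat I}
\newcommand{\can}{{}^{\omega}2}
\newcommand{\baire}{{}^{\omega}\omega}
\newcommand{\env}{\operatorname{env}}
\newcommand{\rest}{{\restriction}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
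\newtheorem{notation}[theorem]{Notation}
\newtheorem{discussion}[theorem]{Discussion}

\title[Completely nonmeasurable unions]{Point-finite families of null sets
have completely nonmeasurable unions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that every point-finite cover of $[0,1]$ by null sets has a
subfamily whose union has inner measure $0$ and outer measure $1$, and that
every subset of $\bbR^d$ has a subset of the same outer measure which avoids
rational distances.
\end{abstract}

\maketitle

\section{Introduction}

This paper proves Cicho\'n's conjecture on nonmeasurable unions for measure
and for category, and answers two questions of Komj\'ath. Let $\bbI$ be the
ideal of null sets or the ideal of meagre sets of $\bbR^d$. A set
$Y\subseteq X\subseteq\bbR^d$ is \emph{$\bbI$-full in $X$} if
\[
X\cap B\notin\bbI\ \Longrightarrow\ Y\cap B\notin\bbI
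\qquad\text{for every Borel set }B.
\]
For the null ideal this implies that $X$ and $Y$ have the same outer measure.
The set $Y$ is \emph{completely $\bbI$-nonmeasurable in $X$} if both $Y$ and
$X\setminus Y$ are $\bbI$-full in $X$.

By the Four Poles Theorem \cite{BCGR}, a point-finite cover of $\bbR^d$ by
members of $\bbI$ has a subfamily whose union is not Borel modulo $\bbI$.
J.~Cicho\'n conjectured that the union can be made completely nonmeasurable
(see \cite{RZ}, where the conjecture is stated for general ideals with a Borel
base). The case of partitions into null sets is also a question of D.~Fremlin,
see \cite[Ch.~1]{Ku14}. \.Zeberski \cite{Ze} obtained the conclusion assuming
that no cardinal $\le2^{\aleph_0}$ is quasi-measurable, and Ra{\l}owski and
\.Zeberski \cite{RZ} weakened this to $<2^{\aleph_0}$. In ZFC the conclusion
was known for partitions into meagre sets \cite{CMRRZ}, while for measure there
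were approximations. Fremlin and Todor\v{c}evi\'c \cite{FT} showed that a
partition of $[0,1]$ into null sets has a subunion of inner measure
$<\varepsilon$ and outer measure $>1-\varepsilon$. Banakh, Ra{\l}owski and
\.Zeberski \cite{BRZ} divided a point-finite family of null sets into finitely
many subfamilies whose unions have inner measure zero within a Borel set of
measure $>1-\varepsilon$.

We remove both the extra assumption and the $\varepsilon$.

\begin{theorem}\label{A}
Every point-finite family $\cA\subseteq\bbI$ can be partitioned into
subfamilies $\cA_k$ $(k<\omega)$ such that each $\bigcup\cA_k$ is completely
$\bbI$-nonmeasurable in $\bigcup\cA$.
\end{theorem}

P.~Komj\'ath \cite{Ko93} asked whether every $X\subseteq\bbR^d$ has a subset of
the same outer measure with no two points at rational distance. His countable
colouring of $\bbR^d$ \cite{Ko94} gives a non-null such subset when $X$ is
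non-null. Kumar \cite{Ku12} answered the question for $d=1$, and Kumar and
Shelah \cite{KS} found independent sets of full outer measure in all graphs on
sets of reals whose components are countable. Komj\'ath then asked whether
countable colouring number suffices \cite[Question 1.2]{Ku21}. This means that,
in some well ordering, each vertex has finitely many earlier neighbours. Kumar
\cite{Ku21} proved the category version for finite colouring number. Both
questions have a positive answer, for both ideals.

\begin{theorem}\label{B}
Let $X\subseteq\bbR^d$, where $1\le d<\omega$.
\begin{enumerate}
\item For every countable set $R$ of positive reals, $X$ has an $\bbI$-full
subset in which no distance belongs to $R$.
\item If $F(x)$ is a finite subset of $X\setminus\{x\}$ for each $x\in X$, then
$X$ has an $\bbI$-full subset $Y$ with $F(x)\cap Y=\emptyset$ for all $x\in Y$.
So every graph on $X$ of countable colouring number has an $\bbI$-full
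independent set.
\end{enumerate}
\end{theorem}

Theorems \ref{A} and \ref{B} are deduced from the next one, in which no
measurability is required of $x\mapsto s(x)$ or $x\mapsto p_x$.

\begin{theorem}\label{C}
Let $(X,\Sigma,\mu)$ be a finite measure space with separable measure algebra,
and let $|\Lambda|\le2^{\aleph_0}$. Let $s:X\to[\Lambda]^{<\omega}$ be such
that $\{x:\lambda\in s(x)\}$ is null for each $\lambda\in\Lambda$.
\begin{enumerate}
\item There are pairwise disjoint $E_k\subseteq\Lambda$ $(k<\omega)$ such that
$\mu^*\{x:s(x)\subseteq E_k\}=\mu(X)$ for every $k$.
\item For any functions $p_x:s(x)\to\omega$ $(x\in X)$ there is
$c:\Lambda\to\omega$ such that $\mu^*\{x:p_x\subseteq c\}=\mu(X)$.
\end{enumerate}
\end{theorem}

As in \cite{GS01}, \cite{Ku12} and \cite{KS}, a counterexample yields a
saturated ideal, and we aim at a contradiction with the theorems of Gitik and
Shelah \cite{GS89}. Here, however, the quotient by the ideal does not come to
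us as a familiar forcing notion. To get hold of it we use an argument resembling the one by which
Shelah \cite{Sh592} bounds the covering number of the null ideal from above.
Conditions of large measure need not be simultaneously compatible, but a fixed
proportion of a long block of them is, and this is enough if independent
coordinates run through all possible patterns on the block. Lemma \ref{average}
gives our argument. We need just one block and a finite average, where
\cite{Sh592} has finitely additive averages.

\begin{notation}\label{not}
A \emph{space} is a finite measure space $(X,\Sigma,\mu)$ which is separable:
some countable $\cU\subseteq\Sigma$ is dense for the pseudometric
$\mu(K\triangle L)$. Atoms are allowed.
\begin{itemize}
\item $\mu^*$ is outer measure, and \emph{null} means of outer measure zero.
Recall that $\mu^*$ is continuous along increasing sequences.
\item $\env(Y)$ is a measurable superset of $Y$ of measure $\mu^*(Y)$. So
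$\mu^*(Y\cap K)=\mu(\env(Y)\cap K)$ for $K\in\Sigma$. Modulo null sets, $\env$
commutes with countable unions.
\item $Y'\subseteq Y$ is \emph{full in $Y$} if $\mu^*(Y')=\mu^*(Y)$. If $Y'_k$
is full in $Y_k$ for $k<\omega$, then $\bigcup_kY'_k$ is full in
$\bigcup_kY_k$.
\item Each $Y\subseteq X$ is a space, with the traces of members of $\Sigma$
and the measure $\mu^*$. Its outer measure is the restriction of $\mu^*$.
\item The \emph{sum} of spaces $X_i$ $(i<\omega)$ of bounded total measure is
their disjoint union, the $i$-th measure being multiplied by $2^{-i}$. It is a
space, and a subset is full in it iff each of its traces is full.
\end{itemize}
A set is \emph{$I$-positive} if it is not in the ideal $I$. A $\sigma$-ideal is
\emph{saturated} if every disjoint family of positive sets is countable. A
\emph{normal} ideal on $\kappa$ is proper and $\kappa$-complete, contains the
singletons, and is closed under diagonal unions.
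\end{notation}

\section{Preliminaries}

We collect the results on ideals that will be used, and prove an approximate
form of Theorem \ref{C}.

\begin{fact}[Gitik and Shelah \cite{GS89}; see also {\cite[Ch.~54]{Fr}}]
\label{GS}
Let $|\Lambda|\le2^{\aleph_0}$.
\begin{enumerate}
\item A probability measure which is defined on all subsets of $\Lambda$ and
vanishes on points is not separable.
\item If $I$ is a proper $\sigma$-ideal on $\Lambda$ containing the singletons,
then $\cP(\Lambda)/I$ has no countable dense subset.
\end{enumerate}
\end{fact}

These are usually stated for atomless quotients. Ours are atomless, because
$\Lambda$ carries no countably complete nonprincipal ultrafilter.

\begin{fact}[Ulam, Solovay; see \cite{So} or {\cite[541J, 541L]{Fr}}]
\label{normal}
Let $J$ be a proper saturated $\sigma$-ideal on $\Lambda$ containing the
singletons. There are a regular $\kappa$ with $\aleph_1<\kappa\le|\Lambda|$, a
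set $\Lambda'\subseteq\Lambda$ and $\pi:\Lambda'\to\kappa$ such that
$\{A\subseteq\kappa:\pi^{-1}[A]\in J\}$ is a normal saturated ideal on
$\kappa$.
\end{fact}

\begin{fact}\label{carrier}
Let $I$ be a saturated $\sigma$-ideal on a set $S$.
\begin{enumerate}
\item Every family of subsets of $S$ has an infimum modulo $I$, which is the
intersection of a countable subfamily.
\item For every $\sigma$-ideal $I'\supseteq I$ on $S$ there is $D\subseteq S$,
called a \emph{carrier} of $I'$, such that $I'=\{A:A\cap D\in I\}$. In
particular, if $I$ is $\kappa$-complete then so is $I'$.
\end{enumerate}
\end{fact}

\begin{proof}
(1) holds because there is no $\omega_1$-sequence of sets which decreases
strictly modulo $I$. For (2), let $S\setminus D$ be the union of a maximal
disjoint subfamily of $I'\setminus I$.
\end{proof}

\begin{definition}\label{system}
(1) A \emph{system over $\Lambda$} is a pair $(X,s)$, where $X$ is a space and
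$s:X\to[\Lambda]^{<\omega}$. For $Y\subseteq X$ and $E\subseteq\Lambda$ let
\[
Y[E]=\{x\in Y:s(x)\subseteq E\}.
\]
(2) The system is \emph{thin} if $\{x:\lambda\in s(x)\}$ is null for each
$\lambda$. For an ideal $I$ on $\Lambda$, it is \emph{$I$-thin} if
$\{x:s(x)\cap Z\ne\emptyset\}$ is null for each $Z\in I$.

\noindent
(3) A \emph{selector on $Y\subseteq X$} is a function $f$ on $Y$ with
$f(x)\in s(x)$ for all $x\in Y$.
\end{definition}

Subspaces and sums of thin systems are thin systems in the obvious way.

\begin{proposition}\label{thin}
Let $(X,s)$ be a system over $\Lambda$ and $I$ a $\sigma$-ideal on $\Lambda$.
There are a full $X'\subseteq X$ and $Z\in I$ such that
$(X',\,x\mapsto s(x)\setminus Z)$ is $I$-thin.
\end{proposition}

\begin{proof}
Call $(Y,Z)$ good if $Y\subseteq X$ is non-null, $Z\in I$, and
$x\mapsto s(x)\setminus Z$ is $I$-thin on $Y$. Given $K\in\Sigma$ of positive
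measure, let $n$ be least such that, for some $Z\in I$, the set
$Y=\{x\in K:|s(x)\setminus Z|=n\}$ is non-null. Then $(Y,Z)$ is good: if
$Z'\in I$ met $s(x)\setminus Z$ for a non-null set of $x\in Y$, then $Z\cup Z'$
would give a smaller $n$. Take a maximal family of good pairs $(Y_l,Z_l)$ with
the sets $\env(Y_l)$ pairwise disjoint modulo null sets. It is countable, and
$X'=\bigcup_lY_l$ and $Z=\bigcup_lZ_l$ are as required.
\end{proof}

\begin{definition}\label{split}
Let $\Lambda\subseteq\can$, and let $\cC$ be an algebra of subsets of
$\Lambda$.

\noindent
(1) $\cC_0$ is the countable algebra of traces of clopen sets on $\Lambda$.

\noindent
(2) A \emph{$\cC$-step function} is a function $H:\Lambda\to\omega$ with finite
range whose fibres belong to $\cC$.

\noindent
(3) $\cC$ \emph{splits} a system $(X,s)$ over $\Lambda$ if for every non-null
$Y\subseteq X$ and every selector $f$ on $Y$ there is $C\in\cC$ with
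\[
\mu\big(\env(f^{-1}[C])\cap\env(Y\setminus f^{-1}[C])\big)>0.
\]
\end{definition}

If the displayed measure is zero, then $f^{-1}[C]$ is measurable in the
completion of the space $Y$.

\begin{claim}\label{power}
If $\Lambda\subseteq\can$, then $\cP(\Lambda)$ splits every thin system over
$\Lambda$.
\end{claim}

\begin{proof}
If $Y$ and $f$ are a counterexample, then $C\mapsto\mu^*(f^{-1}[C])/\mu^*(Y)$
is a probability measure on $\cP(\Lambda)$ which vanishes on points. Its
measure algebra embeds in that of $Y$, so it is separable, contrary to
\ref{GS}(1).
\end{proof}

Together with \ref{power}, the following extends the result of \cite{FT}
mentioned in the introduction.

\begin{proposition}\label{approx}
Assume that $\Lambda\subseteq\can$ and that $\cC\supseteq\cC_0$ splits a system
$(X,s)$ over $\Lambda$. For $i<i^*<\omega$ let $Y_i\subseteq X$, and let
$p^i_x:s(x)\to\omega$ for $x\in Y_i$. Then for every $\varepsilon>0$ there is a
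$\cC$-step function $H$ such that
\[
\mu^*\{x\in Y_i:p^i_x\subseteq H\}>\mu^*(Y_i)-\varepsilon
\qquad\text{for all }i<i^*.
\]
\end{proposition}

\begin{proof}
First let $f$ be a selector on a set $Y$. For a finite partition
$\cQ\subseteq\cC$ of $\Lambda$, let $N_\cQ(x)$ be the number of $Q\in\cQ$ with
$x\in\env(f^{-1}[Q])$. Refining $\cQ$ does not decrease $N_\cQ$, except on a
null set. We claim:
\begin{enumerate}
\item[$(*)_1$] for all $N\ge1$ and $\delta>0$ there is $\cQ$ with
$\mu(\env(Y)\setminus\{N_\cQ\ge N\})<\delta$.
\end{enumerate}
Let $S_N$ be the essential supremum of the upward directed family of sets
$\{N_\cQ\ge N\}$. We must show that $S_N=\env(Y)$ modulo null sets. This holds
for $N=1$. If it holds for $N$ but not for $N+1$, then
$K=\{N_\cQ\ge N\}\setminus S_{N+1}$ is non-null for some $\cQ$. Choose
$Q\in\cQ$ with $Y'=K\cap f^{-1}[Q]$ non-null, and take $C\in\cC$ as in
\ref{split}(3) for $f\rest Y'$. Replacing $Q$ by $Q\cap C$ and $Q\setminus C$
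raises the count to at least $N+1$ on a non-null part of $K$, a contradiction.

Next we claim:
\begin{enumerate}
\item[$(*)_2$] given finitely many selectors $f_j$ on sets $V_j$, numbers
$v_j<\omega$ and $\eta>0$, there is a $\cC$-step function $H$ such that
$\mu^*\{x\in V_j:H(f_j(x))=v_j\}>\mu^*(V_j)-\eta$ for all $j$.
\end{enumerate}
Fix $m$ greater than all $v_j$. Let $\cQ$ satisfy $(*)_1$ for every $f_j$, and
give the cells of $\cQ$ independent uniformly distributed values below $m$. A
point which lies in $\env(f_j^{-1}[Q])$ for at least $N$ cells $Q$ has
probability at most $(1-1/m)^N$ that none of these cells receives $v_j$. So the
expected loss of outer measure in $V_j$ is at most $\delta+\mu(X)(1-1/m)^N$.
For small $\delta$ and large $N$ the expected sum of the losses is less than
$\eta$, and $(*)_2$ follows.

Now consider the proposition. At a cost of less than $\varepsilon/2$ in the
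outer measure of each $Y_i$, we may assume that there is $m$ such that, for all
$i$ and $x\in Y_i$, the values of $p_x^i$ are below $m$ and distinct members of
$s(x)$ have distinct restrictions to $m$. Treat the sets
$Q=\{\lambda\in\Lambda:\lambda\rest m=\sigma\}$, for $\sigma\in{}^m2$, one
after another. For $v<m$ let $V_{i,v}$ consist of those $x$ in the current
$Y_i$ for which $s(x)\cap Q$ is a singleton $\{f(x)\}$ and $p_x^i(f(x))=v$.
Apply $(*)_2$ to all the $V_{i,v}$, with target values $v$, to get $H_Q$.
Delete from $Y_i$ the points $x\in V_{i,v}$ with $H_Q(f(x))\ne v$. This lowers
$\mu^*(Y_i)$ by at most $m\eta$. If $2^mm\eta<\varepsilon/2$, the function
which agrees with $H_Q$ on each $Q$ is as required.
\end{proof}

\section{The saturated ideal}

Proposition \ref{approx} gives colourings of $\Lambda$ whose errors tend to
zero, but they may conflict with one another, and we cannot pass to a limit.
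We would like to perform the successive approximations on disjoint parts of
$\Lambda$. For this we need sets which can be used up at no cost.

\begin{definition}\label{rem}
Let $(X,s)$ be a system over $\Lambda$. A set $A\subseteq\Lambda$ is
\emph{removable} if $X[\Lambda\setminus A]$ is full in $X$. Thus $A$ is not
removable iff it has a \emph{witness}: a set $K\in\Sigma$ of positive measure
such that $s(x)\cap A\ne\emptyset$ for every $x\in K$.
\end{definition}

\begin{lemma}\label{sufficient}
Theorem \ref{C} follows from:
\begin{enumerate}
\item[$(\oplus)$] for every thin system over a set $\Lambda$ of size
$\le2^{\aleph_0}$, the set $\Lambda$ is the union of countably many removable
sets.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(X,s)$ be as in \ref{C}. We start with:
\begin{enumerate}
\item[$(*)$] if $X_i\subseteq X$ $(i<\omega)$ and $Y\subseteq X$ is non-null,
then there is $A\subseteq\Lambda$ such that $Y[A]$ is non-null and
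$X_i[\Lambda\setminus A]$ is full in $X_i$ for all $i$.
\end{enumerate}
Let $X^*$ be the sum of the systems $X_i$. Shrinking $Y$, assume that
$s(x)=\{f_0(x),\dots,f_{n-1}(x)\}$ on $Y$, with $n$ fixed. By $(\oplus)$ there
is $C_0$, removable for $X^*$, with $f_0^{-1}[C_0]$ non-null. Replace $X^*$ by
$X^*[\Lambda\setminus C_0]$ and $Y$ by $f_0^{-1}[C_0]$, and repeat with $f_1$
to get $C_1$, and so on. Then $A=\bigcup_{j<n}C_j$ satisfies $(*)$.

(1) We choose pairwise disjoint sets $A_\alpha\subseteq\Lambda$ by induction on
$\alpha<\omega_1$, so that $A_F=\bigcup_{\beta\in F}A_\beta$ is removable for
every finite set $F$ of indices. Write
\[
B_{\alpha,F}=\bigcup\{A_\beta:\beta<\alpha,\ \beta\notin F\}.
\]
We stop at $\alpha$ if $X[B_{\alpha,F}]$ is full in $X$ for every finite
$F\subseteq\alpha$. Otherwise let $F=F_\alpha$ be a counterexample. As $A_F$ is
removable, the set
\[
Y=X[\Lambda\setminus A_F]\setminus\env(X[B_{\alpha,F}])
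\]
is non-null. Apply $(*)$ to $Y$ and the countably many full sets
$X[\Lambda\setminus A_{F'}]$, $F'\in[\alpha]^{<\omega}$, and let
$A_\alpha=A\setminus\bigcup_{\beta<\alpha}A_\beta$. Finite unions remain
removable. Moreover $Y[A]\subseteq X[B_{\alpha+1,F}]$, so
\[
\mu^*(X[B_{\alpha+1,F}])>\mu^*(X[B_{\alpha,F}]).
\]
If we never stopped, then by pressing down $F_\alpha$ would equal a fixed $F$
for uncountably many $\alpha$. The nondecreasing real function
$\alpha\mapsto\mu^*(X[B_{\alpha,F}])$ would then have uncountably many jumps.
So we stop at some countable $\alpha$.

For finite $F\subseteq\alpha$, the full set $X[B_{\alpha,F}]$ is the union of
the countable directed family of sets $X[A_G]$, with
$G\subseteq\alpha\setminus F$ finite. Hence we can choose successively pairwise
disjoint finite $G_l\subseteq\alpha$ with $\mu^*(X[A_{G_l}])>\mu(X)-2^{-l}$.
Partition $\omega$ into infinite sets $N_k$ $(k<\omega)$ and let
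$E_k=\bigcup_{l\in N_k}A_{G_l}$.

(2) Assume $\Lambda\subseteq\can$, and let $\langle H_k:k<\omega\rangle$ list
the $\cC_0$-step functions. The sets $X_k=\{x:p_x\subseteq H_k\}$ cover $X$.
Part (1), applied to their sum, gives disjoint $E_k$ with $X_k[E_k]$ full in
$X_k$. Let $c$ agree with $H_k$ on $E_k$ for each $k$. Then $p_x\subseteq c$
for all $x$ in the full set $\bigcup_kX_k[E_k]$.
\end{proof}

We shall prove $(\oplus)$ by showing that the following situation cannot occur.

\begin{hypothesis}\label{hyp}
\leavevmode
\begin{enumerate}
\item[(a)] $\kappa$ is regular, $\aleph_1<\kappa\le2^{\aleph_0}$, and $I$ is a
normal saturated ideal on $\kappa$;
\item[(b)] $(X,s)$ is an $I$-thin system over $\kappa$, and $\mu(X)=1$;
\item[(c)] every removable subset of $\kappa$ belongs to $I$.
\end{enumerate}
\end{hypothesis}

\begin{lemma}\label{reduction}
If $(\oplus)$ fails, then there are $\kappa$, $I$, $X$, $s$ as in \ref{hyp}.
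\end{lemma}

\begin{proof}
Let $(X_0,s_0)$ over $\Lambda$ be a counterexample, so $\mu(X_0)>0$. Let $J$
consist of the sets covered by countably many removable sets. This is a proper
$\sigma$-ideal, and it contains the singletons by thinness. It is also
saturated. Otherwise there are infinitely many disjoint sets having witnesses
of measure greater than a fixed $\delta>0$. Some $x$ lies in infinitely many of
these witnesses, and then $s_0(x)$ is infinite.

Take $\kappa,\Lambda',\pi$ from \ref{normal}, and let $I$ be the resulting
normal ideal. Put $s_1(x)=\pi[s_0(x)\cap\Lambda']$. If $A$ is removable for
$(X_0,s_1)$, then $\pi^{-1}[A]$ is removable for $(X_0,s_0)$, so $A\in I$. By
\ref{thin} there are a full $X\subseteq X_0$ and $Z\in I$ such that
$s(x)=s_1(x)\setminus Z$ is $I$-thin on $X$. If $A$ is removable for $(X,s)$,
then $A\setminus Z$ is removable for $(X_0,s_1)$, so again $A\in I$. It remains
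to normalize the measure.
\end{proof}

From here through \ref{small} we assume Hypothesis \ref{hyp}.

\begin{discussion}\label{plan}
Call $\cF\subseteq\baire$ \emph{matching} if every member of $\baire$ agrees
infinitely often with some member of $\cF$. In the rest of this section we show
that a matching family of size $<\kappa$ would give $\cP(\kappa)/I$ a countable
dense subset, which is impossible by \ref{GS}(2). There are two steps. In
\ref{countable} the witnesses are replaced by countably many sets of tuples,
and in \ref{dense} the tuples are replaced by single ordinals. In the next
section we produce the small matching family.
\end{discussion}

\begin{definition}\label{tuples}
Let $W\subseteq[\kappa]^{<\omega}$.

\noindent
(1) $W\in\hI$ if some $Z\in I$ meets every member of $W$. So $\hI$ is a
$\kappa$-complete ideal, and $\{\emptyset\}\notin\hI$.

\noindent
(2) For $t\in[\kappa]^{<\omega}$ let
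$W_t=\{\xi<\kappa:t\subseteq\xi\text{ and }t\cup\{\xi\}\in W\}$, and let
$\partial W=\{t:W_t\notin I\}$.

\noindent
(3) A set $A\subseteq\kappa$ \emph{blocks} $W$ if
$W\cap[\kappa\setminus A]^{<\omega}\in\hI$.
\end{definition}

\begin{claim}\label{fubini}
(1) If $W\subseteq[\kappa]^{n+1}$ is $\hI$-positive, then so is
$\partial W\subseteq[\kappa]^n$.

\noindent
(2) $\hI$ is saturated.
\end{claim}

\begin{proof}
(1) Let $Z'=\bigcup\{W_t:t\notin\partial W\}$. By normality, a function which
assigns to each $\xi$ in a positive set a finite subset of $\xi$ is constant on
a positive set. Hence $Z'\in I$. If some $Z\in I$ met every member of
$\partial W$, then $Z\cup Z'$ would meet every member of $W$.

(2) It suffices to prove saturation on each $[\kappa]^n$, which we do by
induction. The case $n=0$ is trivial. Suppose that
$W^\alpha\subseteq[\kappa]^{n+1}$ $(\alpha<\omega_1)$ are disjoint and
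positive. The sets $\bigcup_{\beta\ge\alpha}\partial W^\beta$ decrease and are
positive by (1). By the induction hypothesis they are eventually constant
modulo $\hI$. As $\kappa>\aleph_1$, they have a common member $t$. Then
uncountably many of the disjoint sets $(W^\beta)_t$ are $I$-positive, a
contradiction.
\end{proof}

\begin{lemma}\label{countable}
Suppose that there is a matching family $\cF$ of size $<\kappa$. Then there is
a countable family $\cW$ of $\hI$-positive sets such that every $I$-positive
set blocks a member of $\cW$.
\end{lemma}

\begin{proof}
For $K\in\Sigma$ and $W\subseteq[\kappa]^{<\omega}$ let
\[
\psi_K(W)=\mu^*\{x\in K:s(x)\in W\}.
\]
The $\sigma$-ideal $\hI_K=\{W:\psi_K(W)=0\}$ includes $\hI$, by \ref{hyp}(b).
By \ref{fubini} and \ref{carrier} it is $\kappa$-complete and has a carrier
$D_K$. We claim:
\begin{enumerate}
\item[$(*)$] if $\mu(K)>0$, then there are $\varepsilon>0$ and an
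$\hI$-positive $W\subseteq D_K$ such that $\psi_K(W')\ge\varepsilon$ for every
$\hI$-positive $W'\subseteq W$.
\end{enumerate}
Suppose not. For each $n$, a maximal disjoint family of positive sets
$W'\subseteq D_K$ with $\psi_K(W')<2^{-n}$ is countable and covers $D_K$ modulo
$\hI$. The complement of its union is in $\hI_K$. So there is a partition
$\langle W^{n,v}:v<\omega\rangle$ of $[\kappa]^{<\omega}$, with empty pieces
allowed, such that $\psi_K(W^{n,v})<2^{-n}$ for all $v$. By Borel--Cantelli,
\[
\{t:t\in W^{n,f(n)}\text{ for infinitely many }n\}\in\hI_K
\qquad\text{for each }f\in\cF.
\]
Since $\cF$ is matching, these sets cover $[\kappa]^{<\omega}$. But $\hI_K$ is
proper and $\kappa$-complete. This proves $(*)$.

Let $\cU\subseteq\Sigma$ be countable and dense. For $U\in\cU$ and rational
$\eta>0$, let $D(U,\eta)$ be an infimum modulo $\hI$ of
\[
\{D_L:L\in\Sigma,\ \mu(U\setminus L)<\eta\}.
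\]
Let $\cW$ consist of those $D(U,\eta)$ which are positive.

Let $A\notin I$. By \ref{hyp}(c) it has a witness $K$. Then
$[\kappa\setminus A]^{<\omega}\in\hI_K$, that is, $A$ blocks $D_K$. Take
$\varepsilon$ and $W$ from $(*)$, a positive rational $\eta<\varepsilon/2$, and
$U\in\cU$ with $\mu(U\triangle K)<\eta$. Then $D(U,\eta)\subseteq D_K$ modulo
$\hI$, so $A$ blocks $D(U,\eta)$. Finally, if $\mu(U\setminus L)<\eta$, then
$\psi_L(W\setminus D_L)=0$ gives
\[
\psi_K(W\setminus D_L)\le\mu(K\setminus L)<2\eta<\varepsilon ,
\]
so $W\setminus D_L\in\hI$. Therefore $W\subseteq D(U,\eta)$ modulo $\hI$, and
$D(U,\eta)\in\cW$.
\end{proof}

\begin{lemma}\label{dense}
If there is a family $\cW$ as in the conclusion of \ref{countable}, then
$\cP(\kappa)/I$ has a countable dense subset.
\end{lemma}

\begin{proof}
Shrink each member of $\cW$ to a positive subset of some $[\kappa]^n$. Using
\ref{fubini}(1), enlarge $\cW$ so that $\partial W\in\cW$ whenever $W$ belongs
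to $\cW'=\cW\setminus\{\{\emptyset\}\}$. For $W\in\cW'$ let
\[
\cA_W=\{A\subseteq\kappa:A\text{ blocks }W\text{ but not }\partial W\}.
\]
No set blocks $\{\emptyset\}$, so every $I$-positive set belongs to some
$\cA_W$.

Let $M(A)=\{t\in[\kappa]^{<\omega}:t\cap A\ne\emptyset\}$. By \ref{carrier}(1)
there is a countable $\cB_W\subseteq\cA_W$ such that
$M_W=\bigcap_{B\in\cB_W}M(B)$ satisfies $M_W\setminus M(A)\in\hI$ for all
$A\in\cA_W$. Each $B\in\cB_W$ blocks $W$, so also $W\setminus M_W\in\hI$. Let
$\cO$ be the countable algebra of subsets of $\kappa$ generated by all the
$\cB_W$, and give $\kappa$ the topology with base $\cO$.

\medskip
\noindent\emph{Step A: every $I$-positive $A$ includes, modulo $I$, a closed
$I$-positive set.}

Let $A\in\cA_W$. Choose $Z\in I$ meeting every member of $W\setminus M_W$ and
of $M_W\setminus M(A)$. As $A$ does not block $\partial W$, there is
$t\in\partial W$ disjoint from $A\cup Z$. Consider the closed set
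\[
F=\{\xi<\kappa:t\cup\{\xi\}\in M_W\}
 =\bigcap\{B\in\cB_W:B\cap t=\emptyset\},
\]
where an empty intersection means $\kappa$. If $\xi\in W_t\setminus Z$, then
$t\cup\{\xi\}$ is a member of $W$ disjoint from $Z$, so $\xi\in F$. Hence
$F\notin I$. If $\xi\in F\setminus Z$, then $t\cup\{\xi\}$ is a member of $M_W$
disjoint from $Z$, so it meets $A$, and $\xi\in A$.

\medskip
\noindent\emph{Step B: there are countably many $I$-positive sets such that
every closed $I$-positive set includes one of them modulo $I$.}

Choose one $Z\in I$ which meets every member of $W\cap[O]^{<\omega}$ whenever
$W\in\cW'$, $O\in\cO$ and $W\cap[O]^{<\omega}\in\hI$. For each pair
$(W,O)\in\cW'\times\cO$ choose, if possible, $t(W,O)\in\partial W$ with
$t(W,O)\subseteq O\setminus Z$. The sets $W_{t(W,O)}$ are $I$-positive, and
there are countably many of them.

Let $F$ be closed and $I$-positive, say $F\in\cA_W$. Some member of
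$\partial W$ is disjoint from $F\cup Z$. Being finite, it is included in some
$O\in\cO$ disjoint from $F$. So $t=t(W,O)$ is defined. Let
$\xi\in W_t\setminus F$. Then $t\cup\{\xi\}\subseteq O'$ for some $O'\in\cO$
disjoint from $F$. Since $F$ blocks $W$, we have $W\cap[O']^{<\omega}\in\hI$.
Hence $Z$ meets $t\cup\{\xi\}$, which means that $\xi\in Z$. Thus
$W_t\subseteq F\cup Z$.

\medskip
The two steps together prove the lemma.
\end{proof}

\section{Completion of the proof of Theorem \ref{C}}

We keep Hypothesis \ref{hyp}. Fix an injection $z:\kappa\to\can$, and use it to
identify $\kappa$ with a subset of $\can$ when applying
\ref{split}--\ref{approx}. By \ref{power}, Proposition \ref{approx} is
available for $\cC=\cP(\kappa)$.

\begin{discussion}
To get a small matching family we need \ref{approx} for the \emph{countable}
algebra $\cC_0$. The only obstacle is that forcing with $\cP(\kappa)/I$ might
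add a random real, which would make the covering number of the null ideal at
least $\kappa$. We exclude this by an argument resembling one in the last section of
\cite{Sh592}. The witnesses play the part of the partial random conditions, and
the functions $u_n$ below play the part of the Cohen coordinates. Lemmas
\ref{average} and \ref{small} also have relatives in the work of Cicho\'n and
Pawlikowski \cite{CP} on adding a single Cohen real.
\end{discussion}

\begin{lemma}\label{average}
There are no $I$-positive $P\subseteq\kappa$ and $y:P\to\can$ such that
$y^{-1}[N]\in I$ for every Lebesgue null set $N\subseteq\can$.
\end{lemma}

\begin{proof}
Suppose that $P$ and $y$ exist. By $\kappa$-completeness, fewer than $\kappa$
null sets do not cover $\can$. Let $V_n={}^n2$ and identify $\prod_nV_n$ with
$\can$ by concatenation. The set of points of $\prod_nV_n$ which agree
infinitely often with a given point is null. So:
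\begin{enumerate}
\item[$(*)_1$] for any fewer than $\kappa$ members of $\prod_nV_n$, some
$g\in\prod_nV_n$ is eventually different from each of them.
\end{enumerate}

Choose $m_n\ge1$ such that $Y_n=\{x:|s(x)|\le m_n\}$ has outer measure
$>1-2^{-n}$. Let $l_n=n(m_n+1)$, so that
\[
2^{l_n}=2^n\,|V_n|^{m_n}.
\]
Let $\Phi_n$ be the finite set of all functions from ${}^{l_n}2$ to $V_n$. Let
$\xi_0(x)<\xi_1(x)<\dots$ enumerate $s(x)$. Each sequence
$\bar w=\langle w_j:j<m_n\rangle$ from $\Phi_n$ prescribes, for $x\in Y_n$, the
function $\xi_j(x)\mapsto w_j$ on $s(x)$. Apply \ref{approx} to these finitely
many prescriptions, coding $\Phi_n$ by natural numbers. We get
$u_n:\kappa\to\Phi_n$ such that each of the sets
\[
Y_n^{\bar w}=\{x\in Y_n:u_n(\xi_j(x))=w_j\text{ for all }j<|s(x)|\}
\]
has outer measure $>\mu^*(Y_n)-2^{-n}|\Phi_n|^{-m_n}$. Let
$G_n=\bigcap_{\bar w}\env(Y_n^{\bar w})$. Then:
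\begin{enumerate}
\item[$(*)_2$] $\mu(G_n)>1-2^{1-n}$, and every measurable $K\subseteq G_n$ of
positive measure meets every $Y_n^{\bar w}$.
\end{enumerate}

For $\alpha\in P$ and $\xi<\kappa$ define $h_{\alpha,\xi}\in\prod_nV_n$ by
\[
h_{\alpha,\xi}(n)=u_n(\xi)\big(y(\alpha)\rest l_n\big).
\]
By $(*)_1$ choose $g_\xi\in\prod_nV_n$ eventually different from
$h_{\alpha,\xi}$ for all $\alpha\in P\cap\xi$. For each $\alpha\in P$, by
$\sigma$-completeness, there is $k_\alpha$ such that
\[
A_\alpha=\{\xi>\alpha:g_\xi(n)\ne h_{\alpha,\xi}(n)
\text{ for all }n\ge k_\alpha\}\notin I.
\]
By \ref{hyp}(c), $A_\alpha$ has a witness $K_\alpha$. There are an $I$-positive
$S\subseteq P$, $k<\omega$ and $\delta>0$ with $k_\alpha=k$ and
$\mu(K_\alpha)\ge\delta$ for all $\alpha\in S$. As $S\notin I$, the set $y[S]$
has Lebesgue outer measure $\rho>0$.

Fix $n\ge k$ with $2^{1-n}\le\delta/2$ and $2^n\rho\delta/2\ge1$. There is a
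finite $S'\subseteq S$ of size at least $\rho2^{l_n}$ on which
$\alpha\mapsto y(\alpha)\rest l_n$ is injective. Averaging over this block,
\[
\int_{G_n}|\{\alpha\in S':x\in K_\alpha\}|\,d\mu(x)
\ \ge\ |S'|\,\frac{\delta}{2}\ \ge\ |V_n|^{m_n}.
\]
Hence there are $|V_n|^{m_n}$ distinct members of $S'$ whose witnesses
intersect $G_n$ in a common set $K$ of positive measure. Index them as
$\alpha(\bar v)$, where $\bar v=\langle v_j:j<m_n\rangle$ runs through all
sequences from $V_n$. The strings $y(\alpha(\bar v))\rest l_n$ are distinct, so
there are $w_j\in\Phi_n$ $(j<m_n)$ with
\[
w_j\big(y(\alpha(\bar v))\rest l_n\big)=v_j
\qquad\text{for all }\bar v\text{ and }j.
\]
By $(*)_2$ pick $x\in K\cap Y_n^{\bar w}$, and write $\xi_j=\xi_j(x)$. Choose
$\bar v$ with $v_j=g_{\xi_j}(n)$ for all $j<|s(x)|$, and let
$\alpha=\alpha(\bar v)$. For each $j<|s(x)|$,
\[
h_{\alpha,\xi_j}(n)=w_j\big(y(\alpha)\rest l_n\big)=v_j=g_{\xi_j}(n),
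\]
so $\xi_j\notin A_\alpha$. Thus $s(x)\cap A_\alpha=\emptyset$, although
$x\in K_\alpha$. This is a contradiction.
\end{proof}

\begin{claim}\label{clopen}
$\cC_0$ splits $(X,s)$.
\end{claim}

\begin{proof}
Let $Y$ and $f$ be a counterexample. Then $z\circ f$ is measurable on the
completion of $Y$. It sends the normalized measure of $Y$ to a Borel
probability measure on $\can$, which vanishes on points by thinness. Let
$\varphi:\can\to\can$ be a Borel map sending that measure to Lebesgue measure.
By \ref{hyp}(b), the proper $\sigma$-ideal
$I'=\{A\subseteq\kappa:f^{-1}[A]\text{ is null}\}$ includes $I$. Let
$P\notin I$ be a carrier of $I'$. For each Lebesgue null $N$ we have
$(\varphi\circ z)^{-1}[N]\in I'$. So $y=(\varphi\circ z)\rest P$ contradicts
\ref{average}.
\end{proof}

\begin{lemma}\label{small}
There is a matching family of size $<\kappa$.
\end{lemma}

\begin{proof}
We use twice the following consequence of \ref{hyp}(c):
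\begin{enumerate}
\item[$(*)$] if for infinitely many $n$ the set $A\subseteq\kappa$ is disjoint
from some $E$ with $\mu^*(X[E])>1-2^{-n}$, then $A\in I$.
\end{enumerate}

We first find a matching family of size $\le\kappa$. Suppose that
$\mu^*(X[E])>1-2^{-n}$. Apply \ref{approx} to two copies of $X[E]$, prescribing
the constant values $0$ and $1$. This divides $E$ into two sets which satisfy
the same strict inequality. By repeated division we obtain disjoint sets
$E_{n,v}\subseteq\kappa$ $(v<\omega)$ with $\mu^*(X[E_{n,v}])>1-2^{-n}$. For
$\alpha<\kappa$ choose $e_\alpha\in\baire$ such that $e_\alpha(n)=v$ whenever
$\alpha\in E_{n,v}$. Given $f\in\baire$ and $k<\omega$, the set
\[
\{\alpha:e_\alpha(n)\ne f(n)\text{ for all }n\ge k\}
\]
is disjoint from $E_{n,f(n)}$ for all $n\ge k$, so it is in $I$ by $(*)$. These
countably many sets do not cover $\kappa$. Hence $\{e_\alpha:\alpha<\kappa\}$
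is matching.

Now suppose that no family of size $<\kappa$ is matching. Let
$\langle H_i:i<\omega\rangle$ list the $\cC_0$-step functions, and for
$\alpha,\xi<\kappa$ put
\[
h_{\alpha,\xi}(n)=H_{e_\alpha(n)}(\xi).
\]
For each $\xi$ choose $g_\xi\in\baire$ eventually different from
$h_{\alpha,\xi}$ for all $\alpha<\xi$. By \ref{clopen} and \ref{approx}, for
each $n$ there is $f(n)<\omega$ such that
\[
E_n=\{\xi:H_{f(n)}(\xi)=g_\xi(n)\}
\quad\text{satisfies}\quad\mu^*(X[E_n])>1-2^{-n}.
\]
Take $\alpha$ with $e_\alpha(n)=f(n)$ for infinitely many $n$. For each $k$,
the set
\[
\{\xi>\alpha:g_\xi(n)\ne h_{\alpha,\xi}(n)\text{ for all }n\ge k\}
\]
is disjoint from $E_n$ for all such $n\ge k$, so it is in $I$ by $(*)$. But the
union of these sets is $\kappa\setminus(\alpha+1)\notin I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Under Hypothesis \ref{hyp}, Lemmas \ref{small}, \ref{countable} and \ref{dense}
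give a countable dense subset of $\cP(\kappa)/I$, contrary to \ref{GS}(2). So
the hypothesis is never satisfied. By \ref{reduction} the statement $(\oplus)$
holds, and \ref{sufficient} gives the theorem.
\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}}

Since spaces may have atoms, measure and category can be treated together.

\begin{claim}\label{transfer}
For $X\subseteq\bbR^d$ there are a space $X^\sharp$ and a map
$q:X^\sharp\to X$ such that preimages of members of $\bbI$ are null, and images
of full sets are $\bbI$-full in $X$.
\end{claim}

\begin{proof}
For the null ideal, regard $X$ as a subspace of $\bbR^d$ with a probability
measure equivalent to Lebesgue measure, and let $q$ be the identity.

For the meagre ideal, consider the rational open boxes $U$ with $X\cap U$
nonmeagre. Make $X\cap U$ a space by giving measure $0$ to its meagre subsets
and measure $1$ to their relative complements. Let $X^\sharp$ be the sum of
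these spaces and $q$ the natural map. If $Y$ is the image of a full set, then
$Y\cap U$ is nonmeagre whenever $X\cap U$ is. As Borel sets have the Baire
property, $Y$ is $\bbI$-full in $X$.
\end{proof}

Composing with $q$, we see that Theorem \ref{C} holds for $X\subseteq\bbR^d$
with ``null'' read as ``in $\bbI$'', the conclusion being that the sets in
question are $\bbI$-full in $X$.

\begin{proof}[Proof of Theorem \ref{A}]
Let $X=\bigcup\cA$, $\Lambda=\cA$ and $s(x)=\{A\in\cA:x\in A\}$. By
point-finiteness $|\Lambda|\le2^{\aleph_0}$. By \ref{C}(1) there are disjoint
$\cA_k\subseteq\cA$ such that each $X_k=\{x\in X:s(x)\subseteq\cA_k\}$ is
$\bbI$-full in $X$. Enlarging $\cA_0$, we may assume that they partition $\cA$.
Now $\bigcup\cA_k$ includes $X_k$ and is disjoint from $X_{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(2)]
Take $q:X^\sharp\to X$ from \ref{transfer}. Apply \ref{thin} to the system
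$a\mapsto F(q(a))$ over $X$ and the ideal of countable sets. We get a countable
$Z\subseteq X$ and a full $X'\subseteq X^\sharp$ on which
$a\mapsto F(q(a))\setminus Z$ is thin. Removing a null set, assume that
$q[X']\cap Z=\emptyset$. For $a\in X'$ let $p_a$ send $q(a)$ to $1$ and each
member of $F(q(a))\setminus Z$ to $0$. The domains form a thin system, so
\ref{C}(2) gives $c:X\to\omega$ such that
$Y=\{q(a):a\in X',\ p_a\subseteq c\}$ is $\bbI$-full in $X$. If $x,y\in Y$ and
$y\in F(x)$, then $y\notin Z$, so $c(y)$ would be both $0$ and $1$.

For a graph of countable colouring number, let $F(x)$ be the set of earlier
neighbours of $x$.
\end{proof}

Theorem \ref{B}(1) is the case $P(x,y)=|x-y|^2-r^2$ $(r\in R)$ of the next
statement. The use of a transcendence basis follows the tradition of countable
colourings of Euclidean spaces; compare \cite{Ko94} and \cite{Sc}.

\begin{theorem}\label{poly}
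Let $\Gamma$ be a countable set of real polynomials $P(x,y)$, where
$x,y\in\bbR^d$, none of which vanishes identically on the diagonal. Then every
$X\subseteq\bbR^d$ has an $\bbI$-full subset $Y$ such that $P(x,y)\ne0$ for all
$x,y\in Y$ and $P\in\Gamma$.
\end{theorem}

\begin{proof}
The zero set of a nonzero polynomial is null and meagre. So we may assume that
$P(x,x)\ne0$ for all $x\in X$ and $P\in\Gamma$.

Let $k\subseteq\bbR$ be a countable field containing all the coefficients, and
let $T$ be a transcendence basis of $\bbR$ over $k$. Put
$\Lambda=[T]^{<\omega}$. For $a\in\Lambda$ let $k_a$ be the field of reals
algebraic over $k(a)$, and let $\mathfrak p(x,a)$ be the ideal of polynomials
over $k_a$ in $d$ variables which vanish at $x$. This polynomial ring is
countable and Noetherian, so we can number its ideals by natural numbers.

For $x\in X$ choose $a_x\in\Lambda$ such that the coordinates of $x$ lie in
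$k_{a_x}$. Let
\[
s(x)=\{a\subseteq a_x:\mathfrak p(x,a)\ne0\},
\]
and for $a\in s(x)$ let $p_x(a)$ be the number of $\mathfrak p(x,a)$. For fixed
$a$, the set $\{x:a\in s(x)\}$ is covered by the zero sets of countably many
nonzero polynomials, so it belongs to $\bbI$. By \ref{C}(2) there is $c$ such
that $Y=\{x\in X:p_x\subseteq c\}$ is $\bbI$-full in $X$.

Suppose that $x,y\in Y$, $P\in\Gamma$ and $P(x,y)=0$. Let $a=a_x\cap a_y$. The
fields $k_{a_x}$ and $k_{a_y}$ are algebraically independent over $k_a$. They
are regular extensions of $k_a$, since $k_a$ is algebraically closed in $\bbR$
and the characteristic is zero. A regular extension is linearly disjoint from
every extension algebraically independent of it \cite[Ch.~VIII, \S4]{La}. So
$k_{a_x}$ and $k_{a_y}$ are linearly disjoint over $k_a$.

With $u$ a tuple of indeterminates, write $P(u,y)=\sum_je_jQ_j(u)$, where the
$e_j\in k_{a_y}$ are linearly independent over $k_a$ and the $Q_j$ are
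polynomials over $k_a$. By linear disjointness, $P(x,y)=0$ gives $Q_j(x)=0$ for
all $j$. Since $P(y,y)\ne0$, some $Q_j(y)$ is not zero. Thus
$\mathfrak p(x,a)\not\subseteq\mathfrak p(y,a)$. Expanding $P(x,u)$ instead, we
get $\mathfrak p(y,a)\not\subseteq\mathfrak p(x,a)$. So the two ideals are
nonzero and distinct. Hence $a\in s(x)\cap s(y)$ and $p_x(a)\ne p_y(a)$, which
is impossible as $c$ extends both $p_x$ and $p_y$.
\end{proof}

\begin{remark}
(1) In \ref{A} and \ref{C}(1) we cannot ask for $\aleph_1$ pieces. Shelah
\cite{Sh619} showed, from a measurable cardinal, that the null ideal restricted
to a non-null set of reals may be saturated; consider the singletons of such a
set.

\noindent
(2) In \ref{B}(2) we cannot allow $F(x)$ to be countable. Under CH, let $F(x)$
be the set of predecessors of $x$ in a well ordering of $\bbR$ of type
$\omega_1$.
\end{remark}

\begin{thebibliography}{99}

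\bibitem{BRZ} T.~Banakh, R.~Ra{\l}owski and Sz.~\.Zeberski, \emph{The Set-Cover
game and nonmeasurable unions}, arXiv:2011.11342.

\bibitem{BCGR} J.~Brzuchowski, J.~Cicho\'n, E.~Grzegorek and
C.~Ryll-Nardzewski, \emph{On the existence of nonmeasurable unions}, Bull.
Polish Acad. Sci. Math. 27 (1979), 447--448.

\bibitem{CMRRZ} J.~Cicho\'n, M.~Morayne, R.~Ra{\l}owski, C.~Ryll-Nardzewski and
Sz.~\.Zeberski, \emph{On nonmeasurable unions}, Topology Appl. 154 (2007),
884--893.

\bibitem{CP} J.~Cicho\'n and J.~Pawlikowski, \emph{On ideals of subsets of the
plane and on Cohen reals}, J. Symbolic Logic 51 (1986), 560--569.

\bibitem{Fr} D.~H.~Fremlin, \emph{Measure Theory}, Vol.~5: \emph{Set-theoretic
Measure Theory}, Torres Fremlin, Colchester.

\bibitem{FT} D.~H.~Fremlin and S.~Todor\v{c}evi\'c, \emph{Partitions of $[0,1]$
into negligible sets}, note, 2004.

\bibitem{GS89} M.~Gitik and S.~Shelah, \emph{Forcings with ideals and simple
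forcing notions}, Israel J. Math. 68 (1989), 129--160.

\bibitem{GS01} M.~Gitik and S.~Shelah, \emph{More on real-valued measurable
cardinals and forcing with ideals}, Israel J. Math. 124 (2001), 221--242.

\bibitem{Ko93} P.~Komj\'ath, \emph{Set theoretic constructions in Euclidean
spaces}, in: New Trends in Discrete and Computational Geometry (J.~Pach, ed.),
Springer, 1993, 303--325.

\bibitem{Ko94} P.~Komj\'ath, \emph{A decomposition theorem for $\bbR^n$}, Proc.
Amer. Math. Soc. 120 (1994), 921--927.

\bibitem{Ku12} A.~Kumar, \emph{Avoiding rational distances}, arXiv:1207.5029.

\bibitem{Ku14} A.~Kumar, \emph{On some problems in set-theoretic real
analysis}, Ph.D. thesis, University of Wisconsin--Madison, 2014.

\bibitem{Ku21} A.~Kumar, \emph{A note on a question of Komj\'ath}, RIMS
K\^oky\^uroku 2198.

\bibitem{KS} A.~Kumar and S.~Shelah, \emph{A transversal of full outer
measure}, Adv. Math. 321 (2017), 475--485.

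\bibitem{La} S.~Lang, \emph{Algebra}, revised third edition, Springer, 2002.

\bibitem{RZ} R.~Ra{\l}owski and Sz.~\.Zeberski, \emph{Completely nonmeasurable
unions}, arXiv:1003.0918.

\bibitem{Sc} J.~H.~Schmerl, \emph{Countable partitions of Euclidean space},
Math. Proc. Cambridge Philos. Soc. 120 (1996), 7--12.

\bibitem{Sh592} S.~Shelah, \emph{Covering of the null ideal may have countable
cofinality}, Fund. Math. 166 (2000), 109--136; arXiv:math/9810181.

\bibitem{Sh619} S.~Shelah, \emph{The null ideal restricted to some non-null set
may be $\aleph_1$ saturated}, Fund. Math. 179 (2003), 97--129.

\bibitem{So} R.~M.~Solovay, \emph{Real-valued measurable cardinals}, in:
Axiomatic Set Theory, Proc. Sympos. Pure Math. XIII, Part~I, Amer. Math. Soc.,
1971, 397--428.

\bibitem{Ze} Sz.~\.Zeberski, \emph{On completely nonmeasurable unions}, Math.
Log. Quart. 53 (2007), 38--42.

\end{thebibliography}

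\end{document}
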